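\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\db}{\overline\partial}
\newcommand{\C}{\mathbb C}
\newcommand{\oB}{\overline B}
\newcommand{\var}{\varepsilon}
\title{The Dolbeault lemma in $l^p$ spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\section{Introduction}

This paper is about the equation
\[
\db u=f\qquad(\db f=0)\tag{1.1}
\]
for a $(0,q)$ form $f$ on an open subset of an infinite dimensional complex Banach space. We solve it in $l^1$ for every $q\ge1$. We also show that in all the other spaces $l^p$, Hilbert space included, it need not have local solutions, whatever the degree $q$, even when $f$ is of class $C^\infty$.

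The basic positive result is due to Lempert [L2]. He solved (1.1) on a ball in $l^1$ when $q=1$ and $f$ is Lipschitz continuous on the smaller concentric balls. In [L3] he passed to pseudoconvex open subsets of $l^1$. Defant and Zerhusen [DZ] carried local solvability over to $\mathcal L_1$ spaces, and Patyi [P2, P3] made their result global. All these theorems concern $(0,1)$ forms. Real analytic closed forms of any positive degree are locally exact in every Banach space [L1, Proposition 3.2]; see [S] for the global theory. In Hilbert space one also has Raboin's solutions on certain thin subsets [R], and weak solutions with respect to Gaussian measures [YZ].

In the negative direction, Coeur\'e found a closed $(0,1)$ form of class $C^1$ on $l^2$ that is nowhere exact (see [M]), and Lempert found one of class $C^{p-1}$ on $l^p$ for integer $p$ [L2, Theorem 9.1]. Letting $p\to\infty$, Patyi [P1] obtained a $C^\infty$ example on a sum of finite dimensional $l^p$ spaces. He pointed out that the case of smooth forms on Hilbert space, singled out already in [L2], remained open.

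Here is our first result. The terminology is explained in Section 2. Dini continuity is weaker than H\"older continuity with any exponent.

\begin{theorem}
Let $q\ge1$, $m=0,1,\dots,\infty$, and $0<R\le\infty$. Let $f$ be a $\db$-closed $(0,q)$ form of class $C^m$ on the ball $B(R)\subset l^1$. Suppose that $f$ and each of its derivatives of order $\le m$ are Dini continuous on every ball $\oB(r)$, $r<R$. Then there is a $(0,q-1)$ form $u$ of class $C^m$ on $B(R)$ such that $\db u=f$.
\end{theorem}

The case $q=1$, $m=0$, together with elliptic regularity [L2, Proposition 2.3], contains the main theorem of [L2]. In this case the hypothesis is the best possible: in Section 8 we give a counterexample for every concave modulus of continuity that violates Dini's condition.

If one asks less of the solution, no global bounds on $f$ are needed, and the ball can be replaced by any pseudoconvex set.

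\begin{theorem}
Let $V$ be $l^1$, $L^1[0,1]$, or any other $\mathcal L_1$ space with a Schauder basis, and let $\Omega\subset V$ be open and pseudoconvex. If $q\ge1$ and $f$ is a locally H\"older continuous, $\db$-closed $(0,q)$ form on $\Omega$, then (1.1) has a jointly continuous solution on $\Omega$. When $q=1$ it suffices that $f$ be locally Dini continuous.
\end{theorem}

Lempert asked in [L2] why $l^1$ should be special, and expected that similar theorems would hold in other spaces. In most classical spaces they do not. Write $l^p_N$ for $\C^N$ with the $l^p$ norm. We say that $V$ \emph{contains the $l^p_N$ uniformly complemented} if for each $N$ there are operators $J\colon l^p_N\to V$ and $P\colon V\to l^p_N$ with $PJ=\mathrm{id}$ and $\|J\|\,\|P\|$ bounded independently of $N$.

\begin{theorem}
Suppose a Banach space $V$ contains the $l^2_N$ or the $l^\infty_N$ uniformly complemented, and let $q\ge1$. Then there is a $\db$-closed $(0,q)$ form $f$ of class $C^\infty$ on $V$, with each derivative bounded on bounded sets, such that (1.1) has no jointly continuous solution on any nonempty open set.

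In the case of $l^2_N$, given any positive numbers $\sigma_m\to\infty$, one can arrange that
\[
\sup_{B(r)}\|D^mf\|\le C_r\,m!\,\sigma_m^m,\qquad m=0,1,\dots,\quad 0<r<\infty.\tag{1.2}
\]
\end{theorem}

With bounded $\sigma_m$, (1.2) would make $f$ real analytic, hence locally exact. Thus in Hilbert space, on the scale (1.2), real analyticity is the threshold for local solvability.

\begin{corollary}
(a) Let $q\ge1$ and $1\le p\le\infty$. Equation (1.1) has continuous local solutions for all closed $(0,q)$ forms of class $C^\infty$ on $l^p$ if and only if $p=1$. The same holds for $L^p[0,1]$.

(b) Theorem 1.3 applies to every infinite dimensional Banach space that carries a nonzero $C^2$ function with bounded support. In particular, it applies whenever such a space has smooth partitions of unity.

(c) There is a formally integrable almost complex structure of class $C^\infty$ on a Hilbert manifold for which no nonempty open subset is biholomorphic to an open subset of a Banach space.
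\end{corollary}

Part (b) answers the question in [L2] about spaces with smooth partitions of unity. Part (c) answers the question about the Newlander--Nirenberg theorem with which [P1] ends.

Some matters remain open. For $q\ge2$ we obtain $C^\infty$ solutions only under the bounds of Theorem 1.1. For an arbitrary closed $C^\infty$ form in $l^1$ that theorem gives local solutions of any finite smoothness $m$, on neighborhoods that may shrink with $m$. We prove the sharpness of Dini's condition only for $q=1$. Finally, we do not classify all Banach spaces in which (1.1) is locally solvable.

We now describe the proofs. For Theorem 1.1 we integrate $f$ along the segment from a point $x$ to $z$, as in the Poincar\'e lemma. This solves (1.1) up to an error of the form $\sum(z_\nu-x_\nu)\,\partial\Phi/\partial x_\nu$. If $\Phi$ were holomorphic in $x$, Cauchy's formula would let us put $x=z$ and remove the error. It is not, but we apply Cauchy's formula regardless, computing each Taylor coefficient on a torus of its own. The error then turns into an exact form, with an explicit primitive. The choice of tori and the lemma that makes the resulting series converge come from [L2]. Neither induction on the dimension nor an approximation theorem is needed. This occupies Sections 3 and 4, and Theorem 1.2 is derived in Section 5.

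Theorem 1.3 rests on a dimension count, made in Section 6. In $\C^N$ there are exponentially many almost orthogonal unit vectors. Arbitrary bounded values at these points can be interpolated by a function that transforms under rotations like a homogeneous polynomial of degree $n$, and whose $\db$ is exponentially small in $n$. When $n$ is a small multiple of $N$ there are too few polynomials of degree $n$ to do the same. In Section 7 we assemble the resulting finite dimensional examples by condensation of singularities, as Patyi did in [P1].

\section{Background}

Let $V$ be a complex Banach space. We write $B(a,r)$ and $\oB(a,r)$ for open and closed balls, and omit the center when it is $0$. Let $\Lambda^q$ be the Banach space of bounded alternating forms on $V^q$ that are conjugate linear in each variable, with $\Lambda^0=\C$. For $v\in V$ let $\iota_v\colon\Lambda^q\to\Lambda^{q-1}$ be the substitution of $v$ in the first variable.

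A $(0,q)$ form on an open $\Omega\subset V$ is a map $f\colon\Omega\to\Lambda^q$, with values written $f(z;\xi_1,\dots,\xi_q)$. The classes $C^m$ and the derivatives $D^mf$ refer to this map and to real Fr\'echet differentiation. We call $f$ \emph{jointly continuous} if it is continuous as a function on $\Omega\times V^q$. This is the notion of continuity used in [L2]. It follows from $f\in C^0$, and it implies that $\|f\|$ is locally bounded.

With $D_\xi$ the directional derivative, put $\partial_\xi=(D_\xi-iD_{i\xi})/2$ and $\db_\xi=(D_\xi+iD_{i\xi})/2$. For $f\in C^1$,
\[
\db f(z;\xi_0,\dots,\xi_q)=\sum_j(-1)^j\,\db_{\xi_j}f(z;\xi_0,\dots,\widehat{\xi_j},\dots,\xi_q).\tag{2.1}
\]
In particular,
\[
\db(\iota_vf)=\db_vf\qquad\text{if }\db f=0.\tag{2.2}
\]
For jointly continuous forms, $\db u=f$ means that the equation holds in the sense of distributions on each finite dimensional subspace. Closedness is understood in the same way. Mollification shows that the equation survives pullback by continuous affine maps. It also survives limits that are locally uniform on finite dimensional subspaces.

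We denote by $e_\nu$ the standard basis of $l^1$, identify $\C^N$ with the span of $e_1,\dots,e_N$, and put $B_N(R)=B(R)\cap\C^N$. The coordinate projections $l^1\to\C^N$ tend to the identity uniformly on compact sets. Hence $\db u=f$ holds on $B(R)\subset l^1$ as soon as it holds on every $B_N(R)$. We abbreviate $\partial_{e_\nu}$ and $\db_{e_\nu}$ to $\partial_\nu$ and $\db_\nu$.

If $g$ maps $\oB(r)$ to a Banach space, put
\[
\omega_{g,r}(s)=\sup\{\|g(z)-g(w)\|:z,w\in\oB(r),\ \|z-w\|\le s\},
\]
\[
[g]_r=\sup_{\oB(r)}\|g\|+\int_0^r\omega_{g,r}(s)\,\frac{ds}s.
\]
We say that $g$ is \emph{Dini continuous} on $\oB(r)$ if $[g]_r<\infty$, and similarly for balls with other centers. Such maps are uniformly continuous and form a Banach space. The norm $[g]_r$ increases with $r$.

The letter $k$ will denote a multiindex, that is, a sequence of nonnegative integers $k_\nu$ with $|k|=\sum k_\nu<\infty$. We put $z^k=\prod z_\nu^{k_\nu}$, with $0^0=1$. The following is a special case of [L2, Lemma 4.1].

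\begin{lemma}
The series $\sum_k|k|^{|k|}k^{-k}|z^k|$ converges on $B(1)\subset l^1$, and its sum is continuous.
\end{lemma}

\section{The key lemma}

In this section and the next we work in $l^1$. Fix radii $0<r_0\le r_1\le\dots$ with $r_n<R$ and $r_n\to R$. For a multiindex $k$ with $|k|=n$ put
\[
\rho(k)=\frac{r_n\,k}{n+1},\qquad c_k=\frac{n^n}{k^k\,r_n^n}.
\]
Suppose $\rho\ge0$ is a finitely supported sequence with $\rho_j>0$ whenever $k_j>0$. We define
\[
I_{k,\rho}\,\varphi=\int\varphi(x)\,x^{-k}\,d\theta,\qquad x=(\rho_je^{i\theta_j})_j,
\]
where $d\theta$ is the Haar probability measure in the angles $\theta_j$. For holomorphic $\varphi$ this is a Taylor coefficient, and does not depend on $\rho$. We need to know how it changes, for general $\varphi$, between two neighboring tori.

Given $k$ and $\nu$, with $|k|=n$, let
\[
\rho=(1-s)\rho(k)+s\rho(k+e_\nu),\qquad x=(\rho_je^{i\theta_j})_j,\qquad \dot x=\partial x/\partial s,\qquad 0\le s\le1.
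\]
Since $\rho\ge r_nk/(n+2)$ coordinatewise and $(n+2)^n\le e^2n^n$, we have
\[
\|x\|\le r_{n+1},\qquad\|\dot x\|\le2r_{n+1},\qquad|x^{-k}|\le e^2c_k.\tag{3.1}
\]
For a Dini continuous $(0,1)$ form $\alpha$ on $\oB(r_{n+1})$, with values in any Banach space, define
\[
S_{k\nu}\alpha=\left[\int e^{-2i\theta_\nu}\alpha(x;e_\nu)\,x^{-k}\,d\theta\right]_{s=0}^{s=1}
+2(k_\nu+1)\int_0^1\left(\int\alpha(x;\dot x)\,x^{-k-e_\nu}\,d\theta\right)ds.\tag{3.2}
\]

\begin{proposition}
The integral with respect to $s$ in (3.2) converges absolutely, and
\[
\|S_{k\nu}\alpha\|\le C(n+1)(1+r_{n+1})\,c_k\,[\alpha]_{r_{n+1}},
\]
where $C$ depends only on $r_0$.
\end{proposition}

\begin{proof}
The first term in (3.2) is estimated by (3.1). So is the second if $k_\nu\ge1$, for then $(k_\nu+1)/|x_\nu|\le2(n+2)/r_0$.

Suppose $k_\nu=0$. Then $|x_\nu|=\tau s$ with $\tau=r_{n+1}/(n+2)$. Put $x'=x-x_\nu e_\nu$. As a function of $\theta_\nu$, the expression $\alpha(x';\dot x)x^{-k-e_\nu}$ is a combination of $e^{-i\theta_\nu}$ and $e^{-2i\theta_\nu}$, because $\alpha$ is conjugate linear in $\dot x$. Its integral therefore vanishes, and we may replace $\alpha(x;\dot x)$ by $\alpha(x;\dot x)-\alpha(x';\dot x)$. The second term in (3.2) is then at most
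\[
4e^2r_{n+1}c_k\int_0^1\frac{\omega_{\alpha,r_{n+1}}(\tau s)}{\tau s}\,ds\le4e^2(n+2)\,c_k\,[\alpha]_{r_{n+1}}.\qedhere
\]
\end{proof}

\begin{lemma}
Let $\varphi$ be a smooth vector valued function on $B_N(R)$, and let $k+e_\nu$ be supported in $\{1,\dots,N\}$. Then
\[
I_{k,\rho(k+e_\nu)}\,\partial_\nu\varphi-I_{k,\rho(k)}\,\partial_\nu\varphi=S_{k\nu}(\db\varphi).
\]
\end{lemma}

\begin{proof}
Put $k'=k+e_\nu$ and let $0<s\le1$, so that $\rho$ and $k'$ have the same support. For $j$ in this support we have $-i\,\partial\varphi(x)/\partial\theta_j=x_j\partial_j\varphi-\overline x_j\db_j\varphi$. Integration by parts gives
\[
\int\bigl(x_j\partial_j\varphi-\overline x_j\db_j\varphi-k'_j\varphi\bigr)\,x^{-k'}d\theta=0.\tag{3.3}
\]
With $j=\nu$ this reads
\[
I_{k,\rho}\,\partial_\nu\varphi=\int e^{-2i\theta_\nu}\,\db_\nu\varphi(x)\,x^{-k}d\theta+(k_\nu+1)I_{k',\rho}\,\varphi.\tag{3.4}
\]
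By (3.3) again,
\[
\frac d{ds}I_{k',\rho}\,\varphi=\sum_{k'_j>0}\frac{\dot\rho_j}{\rho_j}\int\bigl(x_j\partial_j\varphi+\overline x_j\db_j\varphi-k'_j\varphi\bigr)x^{-k'}d\theta
=2\int\db\varphi(x;\dot x)\,x^{-k'}d\theta.
\]
Take the difference of (3.4) at $s=1$ and at $s=\var$, insert the last formula, and let $\var\to0$.
\end{proof}

\section{The proof of Theorem 1.1}

Let $f$ be as in Theorem 1.1. We choose the radii $r_n$ to increase so slowly that for each finite $j\le m$
\[
(1+r_n)\,[D^jf]_{r_n}\le C_j(n+1),\qquad n=0,1,\dots.\tag{4.1}
\]
To do so, take $0<R_0<R_1<\dots\to R$ and integers $0=n_0<n_1<\dots$ such that $n_i\ge(1+R_i)[D^jf]_{R_i}$ for $i\ge1$ and $j\le\min(i,m)$. Then put $r_n=R_i$ for $n_i\le n<n_{i+1}$.

For $z\in B(R)$ define a $\Lambda^{q-1}$ valued $(0,1)$ form $H_z$ in the variable $x\in B(R)$ by
\[
H_z(x;v)=\int_0^1t^{q-1}\,\iota_vf\bigl(tz+(1-t)x\bigr)\,dt.
\]
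Let the operators of Section 3 act in the variable $x$, and put
\[
a_k(z)=I_{k,\rho(k)}\,H_z(x;z-x),\qquad b_{k\nu}(z)=S_{k\nu}H_z.
\]
Our solution is
\[
u(z)=\sum_kz^ka_k(z)-\sum_{k,\nu}z^{k+e_\nu}\,b_{k\nu}(z).\tag{4.2}
\]
Theorem 1.1 follows from the next two propositions.

\begin{proposition}
The series (4.2) converges absolutely and defines a $(0,q-1)$ form of class $C^m$ on $B(R)$.
\end{proposition}

\begin{proof}
Fix $r<R$, an integer $n\ge0$, and a finite $j\le m$. Put $r'=\max(r,r_{n+1})$ and $\omega=\omega_{D^jf,r'}$. Let $z,z'\in\oB(r)$ and $\|z-z'\|\le\delta$. Differentiating under the integral sign and using the convexity of $\oB(r')$, we find
\[
[D_z^jH_z]_{r_{n+1}}\le[D^jf]_{r'},\tag{4.3}
\]
\[
[D_z^jH_z-D_z^jH_{z'}]_{r_{n+1}}\le\omega^*(\delta):=\omega(\delta)+2\int_0^{r'}\omega(\min(s,\delta))\,\frac{ds}s.\tag{4.4}
\]
By dominated convergence $\omega^*(\delta)\to0$ as $\delta\to0$. Thus the derivatives $D^j_zH_z$, computed pointwise in $x$, depend continuously on $z$ in the Dini norm. By the fundamental theorem of calculus, $z\mapsto H_z$ is then a $C^m$ map into the Banach space of Dini continuous forms on $\oB(r_{n+1})$.

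Put $d_k=(|k|+1)^3c_k$. Let $\mathcal I$ consist of all multiindices $k$ and all pairs $(k,\nu)$, and consider the following families indexed by $\mathcal I$:
\[
Y(z)=\bigl(a_k(z)/d_k,\ b_{k\nu}(z)/d_k\bigr),\qquad Z(z)=\bigl(d_kz^k,\ -d_kz^{k+e_\nu}\bigr).
\]
Let $Y_n$ be the part of $Y$ with $|k|=n$. By (3.1) and Proposition 3.1, $Y_n(z)$ is obtained from $H_z$ and $z$ by bounded linear and bilinear maps into $l^\infty(\mathcal I,\Lambda^{q-1})$. So $Y_n$ is of class $C^m$. Together with (4.1) and (4.3), the same estimates give
\[
\|D^ja_k\|+\|D^jb_{k\nu}\|\le C(j,r)\,(|k|+1)^2c_k\qquad\text{on }B(r).\tag{4.5}
\]
Hence $\|D^jY_n\|\le C(j,r)/(n+1)$ on $B(r)$. The $Y_n$ occupy disjoint sets of coordinates, so $Y\colon B(R)\to l^\infty(\mathcal I,\Lambda^{q-1})$ is of class $C^m$.

For any $r<R$ we have $(n+1)^3r_n^{-n}=O(r^{-n})$. By Lemma 2.1 the function
\[
\|Z(z)\|_{l^1(\mathcal I)}=(1+\|z\|)\sum_kd_k|z^k|
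\]
is therefore locally bounded on $B(R)$. A locally bounded map into $l^1(\mathcal I)$ whose components are polynomials is holomorphic. In particular $Z$ is of class $C^\infty$. As $u$ is the pairing of $Z$ with $Y$, the proposition follows.
\end{proof}

\begin{proposition}
The form (4.2) satisfies $\db u=f$.
\end{proposition}

\begin{proof}
It suffices to check this on $B_N(R)$. There only the terms with $k$, respectively $k+e_\nu$, supported in $\{1,\dots,N\}$ survive, and they involve only the restriction of $f$ to $\C^N$. So we work in $\C^N$.

Assume first that $f$ is smooth on $B_N(R)$ and that
\[
\sup_{\oB_N(r)}\|Df\|\le C[f]_r,\qquad r_0\le r<R.\tag{4.6}
\]
More generally, the right hand side may be any function of $r$ that satisfies the bound (4.1). Write $w=tz+(1-t)x$, and define
\[
\Phi_z(x)=\int_0^1\frac{t^q}{1-t}\,\bigl(f(w)-f(z)\bigr)\,dt\in\Lambda^q.
\]
This is smooth in $x$, and by (2.2)
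\[
\frac{\partial\Phi_z}{\partial x_\nu}=\int_0^1t^q(\partial_\nu f)(w)\,dt,\qquad
\db_x\Phi_z(x;v)=\int_0^1t^q(\db_vf)(w)\,dt=\db_zH_z(x;v).\tag{4.7}
\]
Here $\db_x$ and $\db_z$ denote the operator $\db$ in the variables $x$ and $z$. Next,
\[
\frac\partial{\partial t}\bigl(t^qf(w)\bigr)=qt^{q-1}f(w)+t^q\sum_\nu\overline{(z_\nu-x_\nu)}\,(\db_\nu f)(w)+t^q\sum_\nu(z_\nu-x_\nu)(\partial_\nu f)(w).
\]
Since $\sum d\overline z_\nu\wedge\iota_{e_\nu}f=qf$, (2.2) shows that the first two terms on the right add up to $\db_z\bigl(t^{q-1}\iota_{z-x}f(w)\bigr)$. Integrating in $t$, and using $q\ge1$, we obtain for all $z,x\in B_N(R)$
\[
f(z)=\db_z\bigl(H_z(x;z-x)\bigr)+\sum_\nu(z_\nu-x_\nu)\frac{\partial\Phi_z}{\partial x_\nu}(x).\tag{4.8}
\]

Apply $\sum_kz^kI_{k,\rho(k)}$ to (4.8). By (3.1), (4.1), (4.6) and Lemma 2.1, the series that arise converge absolutely and locally uniformly in $z$. The left hand side does not depend on $x$, and yields $f(z)$. The first term on the right yields $\sum_k\db(z^ka_k)$.

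To treat the remaining terms put $\psi=\partial\Phi_z/\partial x_\nu$. If $k_\nu=0$, then $x_\nu=0$ on the torus of radii $\rho(k)$, so that $I_{k,\rho(k)}(x_\nu\psi)=0$. We can therefore shift the index, and use Lemma 3.2 and (4.7), to get
\begin{align*}
\sum_kz^kI_{k,\rho(k)}\bigl((z_\nu-x_\nu)\psi\bigr)
&=\sum_kz^{k+e_\nu}\bigl(I_{k,\rho(k)}\psi-I_{k,\rho(k+e_\nu)}\psi\bigr)\\
&=-\sum_kz^{k+e_\nu}S_{k\nu}(\db_zH_z)=-\sum_k\db\bigl(z^{k+e_\nu}b_{k\nu}\bigr).
\end{align*}
In the last step $S_{k\nu}$ commutes with $\db_z$ by Proposition 3.1, since $H$ is smooth in $(z,x)$. Thus $f=\db u$.

For general $f$, take a smooth probability density $\eta$ with compact support in $B_N(r_0)$, and put
\[
f^\var(z)=\int f\bigl((1-\var)z+\var y\bigr)\,\eta(y)\,dy,\qquad0<\var<1.
\]
These forms are smooth and closed on $B_N(R)$. For $r_0\le r<R$ they satisfy
\[
[f^\var]_r\le[f]_r,\qquad\sup_{\oB_N(r)}\|Df^\var\|\le C_\var[f]_r.
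\]
So the first part of the proof applies to $f^\var$ with the same radii $r_n$, and the corresponding forms (4.2) satisfy $\db u^\var=f^\var$. As $\var\to0$ we have $f^\var\to f$ uniformly on $\oB_N(r)$, while $\omega_{f^\var-f,r}\le2\omega_{f,r}$. Hence $[f^\var-f]_r\to0$, and each term of $u^\var$ tends to the corresponding term of $u$. The bound (4.5) with $j=0$ is uniform in $\var$. Therefore $u^\var\to u$ locally uniformly on $B_N(R)$, and $\db u=f$.
\end{proof}

\begin{corollary}
There are absolute constants $c,C>0$ with the following property. Let $f$ be a Dini continuous $(0,q)$ form on the closed unit ball of $l^1_N$, $\db$-closed in the interior. Then (1.1) has a solution on $B_N(c)$ such that
\[
\|u(z)\|\le C[f]_1,\qquad\|u(z)-u(z')\|\le C\bigl([f]_1\delta+\omega^*(\delta)\bigr)\quad\text{if }\|z-z'\|\le\delta.
\]
Here $\omega^*$ is given by (4.4) with $\omega=\omega_{f,1}$ and $r'=1$.
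\end{corollary}

\begin{proof}
Pull $f$ back to $l^1$ by the coordinate projection, and use $R=1$, $r_n=(n+1)/(n+2)$. By (4.3), (4.4) and Proposition 3.1, the map $Y$ satisfies the two stated estimates. The map $Z$ is now independent of $f$, and is bounded and Lipschitz continuous on some ball $B(c)$.
\end{proof}

\section{Pseudoconvex sets}

Recall that $V$ is an $\mathcal L_1$ space if, for some $\lambda$, each finite dimensional subspace of $V$ lies in a finite dimensional subspace $F$ that admits an isomorphism $T\colon l^1_{\dim F}\to F$ with $\|T\|\le1$, $\|T^{-1}\|\le\lambda$. That estimates independent of the dimension can be transferred to such spaces is the idea of [DZ], where $(0,1)$ forms are treated.

\begin{proposition}
Let $f$ be a closed $(0,q)$ form, $q\ge1$, that is Dini continuous near a point of an $\mathcal L_1$ space. Then (1.1) has a continuous solution near this point. If $f$ is H\"older continuous, so is the solution, possibly with a smaller exponent.
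\end{proposition}

\begin{proof}
We can assume that the point is $0$ and $[f]_1<\infty$. For each subspace $F$ as above, Corollary 4.3 provides a solution $u_F$ on $F\cap B(c/\lambda)$. These solutions have a common bound and a common modulus of continuity, a constant multiple of $\delta+\omega^*(\delta)$. The subspaces $F$ are directed by inclusion. Take an ultrafilter that contains all the tails of this directed set, and let $u(z;\xi_1,\dots,\xi_{q-1})$ be the limit of $u_F(z;\xi_1,\dots,\xi_{q-1})$ along it.

The form $u$ inherits the bound and the modulus of continuity. By equicontinuity the convergence is locally uniform on each finite dimensional subspace, so $\db u=f$. Finally, $\omega(\delta)=O(\delta^\alpha)$ implies $\omega^*(\delta)=O(\delta^{\alpha/2})$.
\end{proof}

\begin{proof}[Proof of Theorem 1.2]
We use the following vanishing theorem. If $\Omega$ is a pseudoconvex open set in a Banach space with a Schauder basis, and $\mathcal O$ is its sheaf of holomorphic functions, then $H^q(\Omega,\mathcal O)=0$ for $q\ge1$. For $l^1$ this is in [L3]. In general it follows from [P2, Theorem 1.4] and [P3], which build on [LP].

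When $q=1$, the differences of the local solutions in Proposition 5.1 form a holomorphic cocycle. Splitting this cocycle gives a global solution.

For general $q$, let $\mathcal H^j$ be the sheaf of germs of $(0,j)$ forms $g$ such that $g$ and $\db g$ are H\"older continuous with some exponent. Let $\mathcal A^j\supset\mathcal H^j$ be the sheaf of those $g$ for which $g$ and $\db g$ are jointly continuous. By Proposition 5.1 the complex $\mathcal H^\bullet$ is a resolution of $\mathcal O$.

The sheaves $\mathcal A^j$ are fine. Indeed, being separable, $V$ has an equivalent real norm that is G\^ateaux differentiable off $0$, and the derivative of such a norm is bounded and norm to weak$^*$ continuous [DGZ, Chapters I, II]. Composing with cutoff functions we get functions $0\le\psi\le1$ that equal $1$ near a given point, have arbitrarily small support, and have jointly continuous differential. Given an open cover of $\Omega$, choose a sequence of such functions $\psi_i$, each supported in a member of the cover, so that the interiors of the sets $\{\psi_i=1\}$ cover $\Omega$. Then the functions $\psi_i\prod_{h<i}(1-\psi_h)$ form a locally finite partition of unity, and multiplication by them preserves $\mathcal A^j$.

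Now consider the natural maps to hypercohomology:
\[
\begin{array}{ccl}
H^q\bigl(\Gamma(\Omega,\mathcal H^\bullet)\bigr)&\longrightarrow&\mathbb H^q(\Omega,\mathcal H^\bullet)=H^q(\Omega,\mathcal O)=0\\
\downarrow&&\qquad\downarrow\\
H^q\bigl(\Gamma(\Omega,\mathcal A^\bullet)\bigr)&\longrightarrow&\mathbb H^q(\Omega,\mathcal A^\bullet).
\end{array}
\]
The square commutes, and the lower arrow is an isomorphism because the $\mathcal A^j$ are fine. So the left arrow is zero. Applied to the class of $f$, this says that $f=\db u$ with $u\in\Gamma(\Omega,\mathcal A^{q-1})$.
\end{proof}

\section{Lower bounds in $\C^N$}

In this section $E$ is either $l^2_N$ or $l^\infty_N$, and norms and balls refer to $E$. We put $\kappa=1/2$ in the first case and $\kappa=1$ in the second. With $|\cdot|$ the Euclidean norm,
\[
\|z\|\le|z|\le N^{\kappa-1/2}\|z\|.\tag{6.1}
\]
For a complex measure $\mu$ on the unit sphere of $E$, define
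\[
A(\mu)=\sup\Bigl\{\Bigl|\int\varphi\,d\mu\Bigr|:\varphi\in C^\infty(E),\ \|\db\varphi\|\le1\text{ on }\oB(1)\Bigr\}.
\]

\begin{lemma}
Given $K\ge1$, there is a positive integer $L$ with the following property. For all sufficiently large $n$, and $N=Ln$, there is a measure $\mu$ on the unit sphere of $E$, of total variation at most $1$, such that

(i) $\int\varphi(e^{it}z)\,d\mu(z)=e^{int}\int\varphi\,d\mu$ for all real $t$ and continuous $\varphi$;

(ii) $\int h\,d\mu=0$ for all $h$ holomorphic on $B(2)$;

(iii) $A(\mu)\ge K^n$.
\end{lemma}

\begin{proof}
Put $\delta=1/(4K)$, and choose $L$ so that $e^{\delta^4L/8}>2e(L+1)$. Rescale the vectors of $\{\pm1\}^N$ to have norm $1$ in $E$. Let $\langle\ ,\ \rangle$ be the multiple of the standard Hermitian product for which these vectors have length $1$. In both cases $\langle z,z\rangle\le\|z\|^2$.

As in the Gilbert--Varshamov bound, choose among these vectors a maximal family $w_1,\dots,w_M$ such that $|\langle w_i,w_j\rangle|\le\delta^2/2$ for $i\ne j$. By Hoeffding's inequality, each $w_j$ excludes a proportion at most $2e^{-\delta^4N/8}$ of all $2^N$ vectors. Hence
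\[
M\ge\tfrac12e^{\delta^4Ln/8}>\bigl(e(L+1)\bigr)^n\ge\binom{N+n}n.
\]
So $M$ exceeds the dimension of the space of homogeneous holomorphic polynomials $Q$ of degree $n$. There are therefore numbers $\beta_j$ with $\sum|\beta_j|=1$ and $\sum\beta_jQ(w_j)=0$ for all such $Q$. Define $\mu$ by
\[
\int\varphi\,d\mu=\sum_j\beta_j\int_0^{2\pi}\varphi(e^{it}w_j)\,e^{-int}\,\frac{dt}{2\pi}.
\]
Then (i) is clear, and (ii) follows by expanding $h$ in homogeneous polynomials.

For (iii) we use a sum of powers $\langle z,w_j\rangle^n$, a device familiar from function theory in the ball (cf.\ [RW]), but cut off each term where it is small. Take $\chi\in C^\infty(\mathbb R)$ with $\chi=0$ on $(-\infty,1]$, $\chi=1$ on $[2,\infty)$, and $|\chi'|\le2$. Choose $\var_j$ of modulus $1$ with $\var_j\beta_j=|\beta_j|$, and put
\[
\varphi(z)=\sum_j\var_j\,\langle z,w_j\rangle^n\,\chi\bigl(|\langle z,w_j\rangle|/\delta\bigr).
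\]
Then $\varphi(e^{it}w_j)=e^{int}\var_j$, so that $\int\varphi\,d\mu=1$.

Suppose $\|z\|\le1$, and $|\langle z,w_j\rangle|\ge\delta$ for $d$ values of $j$. Pair $z$ with the sum of these $w_j$, each multiplied by a suitable number of modulus $1$. This gives $(d\delta)^2\le d+d^2\delta^2/2$, whence $d\le2/\delta^2$. Now $\db$ of the $j$th term of $\varphi$ vanishes unless $\delta\le|\langle z,w_j\rangle|\le2\delta$, and has norm at most $(2\delta)^n/\delta$. Thus on $\oB(1)$
\[
\|\db\varphi\|\le2\delta^{-3}(2\delta)^n=2^{1-n}\delta^{-3}K^{-n},
\]
which is at most $K^{-n}$ when $n$ is large.
\end{proof}

For the rest of the section fix $K,n,N,\mu$ as in the lemma, and write $A=A(\mu)$. To handle forms of higher degree we need a function that almost attains $A$, and whose $\db$ is under control with all its derivatives.

\begin{lemma}
The number $A$ is finite. There is a $W\in C^\infty(E)$ such that for all $y,z\in E$, $m\ge0$ and $0<r\le1$
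\[
\|D^m\db W(z)\|\le3(3+\|z\|)^n\sqrt{m!}\,N^{\kappa m},\tag{6.2}
\]
\[
\Bigl|\int W(y+r\zeta)\,d\mu(\zeta)\Bigr|\ge\tfrac12r^nA-6(3+\|y\|)^n.\tag{6.3}
\]
\end{lemma}

\begin{proof}
Let $\varphi$ be as in the definition of $A$. Replacing it by $\int_0^{2\pi}\varphi(e^{it}z)e^{-int}dt/2\pi$ preserves both the bound on $\db\varphi$ and, by (i), the value of $\int\varphi\,d\mu$. So we can assume $\varphi(e^{it}z)=e^{int}\varphi(z)$. Differentiation in $t$ gives $\partial\varphi(y;y)-\db\varphi(y;y)=n\varphi(y)$. Consequently, for $s>0$ and $y=z/s$,
\[
\frac\partial{\partial s}\bigl(s^n\varphi(z/s)\bigr)=-2s^{n-1}\,\db\varphi(y;y).
\]
Put $v(z)=\|z\|^n\varphi(z/\|z\|)$ and $v(0)=0$. This function is locally Lipschitz, agrees with $\varphi$ on the unit sphere, and satisfies $v(\tau z)=\tau^nv(z)$ for $\tau\in\C$. By the last formula and the chain rule,
\[
\|\db v(z)\|\le3\|z\|^{n-1}\qquad\text{almost everywhere.}\tag{6.4}
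\]
By the interior estimate for $\db$ in $\C^N$ [L2, Corollary 3.2], there is a continuous $v'$ on $B(2)$ with $\db v'=\db v$, bounded on $\oB(1)$ by a constant that depends only on $n$ and $N$. By (ii), $\int\varphi\,d\mu=\int v\,d\mu=\int v'\,d\mu$. Thus $A<\infty$. From now on we choose $\varphi$ so that $|\int v\,d\mu|\ge A/2$.

Let $X$ be a standard Gaussian vector in $\mathbb R^{2N}=\C^N$, with density $\phi$, and define
\[
W(z)=\mathbb E\,v\bigl(z+X/\sqrt N\bigr).
\]
Since $n\le N$, we have $\mathbb E|X|^{2n}=2N(2N+2)\cdots(2N+2n-2)\le(4N)^n$. By (6.1) and Minkowski's inequality,
\[
\Bigl(\mathbb E\bigl(1+\|z+X/\sqrt N\|\bigr)^{2n}\Bigr)^{1/2}\le(3+\|z\|)^n.\tag{6.5}
\]
We have $\db W(z)=\mathbb E\,\db v(z+X/\sqrt N)$. Derivatives in directions $\eta_1,\dots,\eta_m$ can be placed on the Gaussian density. This multiplies the integrand by $(-\sqrt N)^m$ and by the Hermite polynomial $(D_{\eta_1}\cdots D_{\eta_m}\phi)/\phi$, evaluated at $X$. The mean square of this polynomial is the permanent of the real Gram matrix of the $\eta_i$, so it is at most $m!\prod|\eta_i|^2$. Now (6.2) follows from the Cauchy--Schwarz inequality, (6.1), (6.4) and (6.5).

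To prove (6.3), put $U(y)=\int v(y+r\zeta)\,d\mu(\zeta)$. This is a locally Lipschitz function with $|U(0)|\ge r^nA/2$. By (6.4), $\|\db U(y)\|\le3(1+\|y\|)^{n-1}$ almost everywhere. The homogeneity of $v$ and (i) give $U(e^{it}y)=U(y)$. Hence $dU(y;y)=2\db U(y;y)$ wherever $U$ is differentiable. Integrating along rays we obtain
\[
|U(y)-U(0)|\le6(1+\|y\|)^n
\]
for almost every $y$, and by continuity for all $y$. The integral in (6.3) equals $\mathbb E\,U(y+X/\sqrt N)$, so (6.3) follows from (6.5).
\end{proof}

We give $E^q$ the maximum of the norms of its $q$ factors.

\begin{proposition}
For each $q\ge1$ there is a smooth closed $(0,q)$ form $G$ on $E^q$ with the following two properties. First,
\[
\|D^mG(z)\|\le q!\,3^q(3+\|z\|)^{qn}\sqrt{m!}\,(qN^\kappa)^m,\qquad m\ge0.\tag{6.6}
\]
Second, suppose $y\in E^q$ and $0<r\le1$ satisfy $(rK)^n\ge24(3+\|y\|)^n$. Then each continuous solution of $\db u=G$ on $B(y,2r)$ has
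\[
\sup_{B(y,2r)}\|u\|\ge\frac{(r^qK)^n}{q\,4^q}.\tag{6.7}
\]
\end{proposition}

\begin{proof}
Write $z=(z^1,\dots,z^q)$ and put $G=\db W(z^1)\wedge\dots\wedge\db W(z^q)$. Its values are $q\times q$ determinants, so (6.6) follows from (6.2) and Leibniz's rule.

Since $A<\infty$, the Hahn--Banach and Riesz theorems provide a measure $\gamma$ on $\oB(1)\times\oB(1)\subset E\times E$, of total variation at most $A$, such that
\[
\int\db\varphi(\zeta;\xi)\,d\gamma(\zeta,\xi)=\int\varphi\,d\mu\tag{6.8}
\]
for all $\varphi$ smooth near $\oB(1)$. For a continuous $(0,q)$ form $\alpha$ on the closed unit ball of $E^q$ put
\[
T(\alpha)=\int\alpha\bigl(z^1,\dots,z^q;\xi^1,\dots,\xi^q\bigr)\,d\gamma(z^1,\xi^1)\cdots d\gamma(z^q,\xi^q),
\]
where $\xi^i$ is regarded as a vector in the $i$th factor of $E^q$.

Let $g$ be a $(0,q-1)$ form that is smooth near this ball. By (2.1), $T(\db g)$ is a sum of $q$ terms. In the term that contains the derivative in the direction $\xi^i$, integrate first over $(z^i,\xi^i)$. By (6.8) this removes the derivative and replaces one factor $\gamma$ by $\mu$. Therefore
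\[
|T(\db g)|\le qA^{q-1}\sup_{\oB(1)}\|g\|.\tag{6.9}
\]
By mollification, (6.9) holds whenever $g$ and $\db g$ are continuous near the ball.

Take for $g$ the pullback of $u$ by $z\mapsto y+rz$. As $r\le1$, we have $\|g\|\le\sup\|u\|$. By (6.8), (6.3), and $r^nA\ge(rK)^n\ge24(3+\|y\|)^n$,
\[
|T(\db g)|=\prod_{i=1}^q\Bigl|\int W(y^i+r\zeta)\,d\mu(\zeta)\Bigr|\ge(r^nA/4)^q.
\]
Comparison with (6.9) gives $\sup\|u\|\ge r^{qn}A/(q4^q)$, and (6.7) follows.
\end{proof}

Since $N=Ln$ and $K$ is arbitrary, this shows that for Euclidean balls and polydiscs the constants in sup norm estimates for $\db$ must grow exponentially with the dimension. This is so even if the solution is sought only on a concentric ball of fixed small radius.

\section{The proof of Theorem 1.3}

We first arrange that the finite dimensional pieces do not interfere with each other.

\begin{proposition}
Suppose $V$ contains the $l^p_N$ uniformly complemented, and let $D_1,D_2,\dots$ be positive integers. Then there are uniformly bounded operators $J_j\colon l^p_{D_j}\to V$ and $P_j\colon V\to l^p_{D_j}$ such that $P_jJ_j=\mathrm{id}$, and $P_iJ_j=0$ for $i\ne j$.
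\end{proposition}

\begin{proof}
Suppose $J_i,P_i$ have been found for $i<j$, and put $d=\sum_{i<j}D_i$. Take $J,P$ as in the hypothesis with $N=(2d+1)D_j$, and split $l^p_N$ into $D_j$ coordinate blocks $X_b$ of dimension $2d+1$. The subspace $F_b\subset X_b$ on which all $P_iJ$, $i<j$, vanish has dimension greater than $d$. The projection $F_b'\subset X_b$ of the span of the ranges of the $PJ_i$, $i<j$, has dimension at most $d$.

Since $\dim F_b>\dim F_b'$, the Krein--Krasnoselskii--Milman lemma [LT, Lemma 2.c.8] gives a unit vector $x_b\in F_b$ at distance $1$ from $F_b'$. Choose a functional $x_b^*$ of norm $1$ on $X_b$ that vanishes on $F_b'$ and has $x_b^*(x_b)=1$. Extend it by zero on the other blocks. Then $J_j\zeta=J\sum_b\zeta_bx_b$ and $P_jz=(x_b^*(Pz))_b$ satisfy the required identities, with $\|J_j\|\le\|J\|$ and $\|P_j\|\le\|P\|$. Normalizing $\|P\|=1$ at each step makes these bounds uniform.
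\end{proof}

\begin{proof}[Proof of Theorem 1.3]
For $j=1,2,\dots$ let $L_j$ correspond to $K=j^4$ in Lemma 6.1. Choose $n_j\ge\max(j,L_j)$ large enough for that lemma. In the case of $l^2_N$ we also require
\[
\bigl(q\sqrt{L_j}\bigr)^m\le2^{n_j}\sigma_m^m\qquad\text{for all }m\ge0,\tag{7.1}
\]
which is possible because $\sigma_m\to\infty$. Let $E_j$ be the space $E$ of dimension $N_j=L_jn_j$, and let $G_j$ be the form on $E_j^q$ given by Proposition 6.3. The norm of $E_j^q$ is within a factor $\sqrt q$ of the $l^2$, respectively $l^\infty$, norm. So Proposition 7.1 gives $J_j\colon E_j^q\to V$ and $P_j\colon V\to E_j^q$, which we can normalize to have $\|P_j\|\le1$ and $\|J_j\|\le\lambda$. Define
\[
f=\sum_jj^{-2n_j}P_j^*G_j.
\]

In either case $N_j^{\kappa m}\le n_j^{2m}\le(2m)!\,e^{n_j}$. By (6.6), the series of $m$th derivatives is dominated on $B(r)$ by a constant times
\[
\sum_j\bigl(e(3+r)^q/j^2\bigr)^{n_j}<\infty.
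\]
Thus $f$ is closed and of class $C^\infty$, and each derivative is bounded on bounded sets. In the case of $l^2_N$ we have $\kappa=1/2$ and $n_j^{m/2}\le\sqrt{m!}\,e^{n_j/2}$. Then (6.6) and (7.1) give
\[
\sup_{B(r)}\|D^mf\|\le q!\,3^q\,m!\,\sigma_m^m\sum_j\bigl(2\sqrt e\,(3+r)^q/j^2\bigr)^{n_j},
\]
which is (1.2).

Suppose that $u$ is a jointly continuous solution of (1.1) near a point $a$. Choose $0<r\le1$ and $M$ so that $u$ is defined on $B(a,2\lambda r)$ and $\|u\|\le M$ there. Put $y_j=P_ja$, and define $\Psi_j\colon E_j^q\to V$ by $\Psi_j(z)=a+J_j(z-y_j)$. Then $P_j\Psi_j$ is the identity, and $P_i\Psi_j$ is constant for $i\ne j$. Hence
\[
\db\bigl(j^{2n_j}\Psi_j^*u\bigr)=G_j\qquad\text{on }B(y_j,2r).
\]
Since $\|y_j\|\le\|a\|$, the estimate (6.7) applies for all large $j$. It gives
\[
q\,4^q\lambda^{q-1}M\ge(r^qj^2)^{n_j},
\]
which is false for large $j$.
\end{proof}

\begin{proof}[Proof of Corollary 1.4]
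(a) Smooth forms are locally Lipschitz continuous, so Proposition 5.1 settles $p=1$. Let $1<p<\infty$. By Khintchine's inequality, the first $N$ Rademacher functions span a copy of $l^2_N$ in $L^p[0,1]$ onto which the orthogonal projection is bounded, with constants independent of $N$. They lie in a subspace isometric to $l^p_{2^N}$. So both $L^p[0,1]$ and $l^p$ contain the $l^2_N$ uniformly complemented. For $p=\infty$, note that copies of $l^\infty_N$ are always complemented, by the Hahn--Banach theorem. (This also covers $c_0$ and $C[0,1]$.)

(b) By a theorem of Fabian, Whitfield and Zizler [FWZ], see also [DGZ, Chapter V], a space with a $C^2$ bump function either contains $c_0$ or is superreflexive. In the first case it contains the $l^\infty_N$ uniformly complemented. In the second it has nontrivial type, so it contains the $l^2_N$ uniformly complemented, by the theorems of Pisier [Pi] and of Figiel and Tomczak-Jaegermann [FT].

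These results may be applied to the underlying real space. Indeed, containing $c_0$ does not depend on the scalars, by the Bessaga--Pe\l czy\'nski criterion. A real factorization $PJ=\mathrm{id}$ of $N$ dimensional Euclidean space gives complex linear maps $J'(x+iy)=Jx+iJy$ and $P'z=Pz-iP(iz)$ with $\operatorname{Re}\operatorname{tr}P'J'=N$. As $P'J'$ is uniformly bounded, a fixed proportion of its singular values exceed $1/2$, and this yields complex factorizations.

(c) Patyi [P1, Theorem 3.1] proves the following. If the unit ball $B$ of a Banach space carries a closed $(0,1)$ form of class $C^\infty$ that is nowhere exact, then $B\times\C$ carries an almost complex structure as in (c). Apply this to the form of Theorem 1.3 on $l^2$.
\end{proof}

\section{An example}

It remains to show that Dini's condition cannot be relaxed in Theorem 1.1. The construction is that of Coeur\'e and Lempert [L2, Section 9], with a different function of one variable.

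\begin{theorem}
Let $\omega\colon[0,\infty)\to[0,\infty)$ be continuous, nondecreasing and concave, with $\omega(0)=0$ and $\int_0^1\omega(s)\,ds/s=\infty$. Then there is a closed $(0,1)$ form $f$ on $l^1$ with $\|f(z)-f(w)\|\le5\,\omega(\|z-w\|)$, for which (1.1) has no continuous solution on any nonempty open set.
\end{theorem}

\begin{proof}
Put $\varphi(\zeta)=\omega(|\zeta|)\,\zeta/\overline\zeta$, $\varphi(0)=0$, and $f(z;\xi)=\sum_\nu\varphi(z_\nu)\overline\xi_\nu$. Let $|\zeta'|\le|\zeta|$ and $\delta=|\zeta-\zeta'|$. If $|\zeta|\le\delta$, then $|\varphi(\zeta)-\varphi(\zeta')|\le2\omega(\delta)$. Otherwise concavity gives
\[
|\varphi(\zeta)-\varphi(\zeta')|\le\omega(\delta)+4\delta\,\omega(|\zeta|)/|\zeta|\le5\,\omega(\delta).
\]
This proves the estimate for $f$.

Let $g(s)=\int_s^1\omega(t)\,dt/t$. The function $-2\zeta g(|\zeta|)$, extended by $0$ at the origin, is continuous, and its $\overline\zeta$ derivative in the sense of distributions is $\varphi$. In particular $f$ is exact on each $\C^N$, hence closed.

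Suppose $u$ is a continuous solution on some open set. We can find in this set a ball $B(a,2r)$, with $a$ finitely supported, on which $|u|\le M$. Let $z$ range over the span of $N$ basis vectors $e_\nu$ with $a_\nu=0$. Then $u(a+z)+2\sum z_\nu g(|z_\nu|)$ is holomorphic for $\|z\|<2r$. Let $\sum\alpha_\nu z_\nu$ be the linear part of its Taylor series. Integrating $e^{-it}u(a+e^{it}z)$ over $t$, we obtain
\[
\Bigl|\sum_\nu z_\nu\bigl(\alpha_\nu-2g(|z_\nu|)\bigr)\Bigr|\le M,\qquad\|z\|<2r.
\]
The choice $z=re_\nu$ shows that each $\alpha_\nu$ is within $M/r$ of $2g(r)$. The choice $z=(r/N)\sum e_\nu$ shows that the average of the $\alpha_\nu$ is within $M/r$ of $2g(r/N)$. Therefore
\[
\int_{r/N}^r\omega(s)\,\frac{ds}s=g(r/N)-g(r)\le M/r
\]
for all $N$, contrary to the assumption on $\omega$.
\end{proof}

\begin{thebibliography}{FWZ}

\bibitem[DZ]{DZ} A. Defant and A. B. Zerhusen, \emph{Local solvability of the $\db$-equation on $\mathcal L_1$-spaces}, Arch. Math. 90 (2008), 545--553.

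\bibitem[DGZ]{DGZ} R. Deville, G. Godefroy and V. Zizler, \emph{Smoothness and renormings in Banach spaces}, Longman, Harlow, 1993.

\bibitem[FWZ]{FWZ} M. Fabian, J. H. M. Whitfield and V. Zizler, \emph{Norms with locally Lipschitzian derivatives}, Israel J. Math. 44 (1983), 262--276.

\bibitem[FT]{FT} T. Figiel and N. Tomczak-Jaegermann, \emph{Projections onto Hilbertian subspaces of Banach spaces}, Israel J. Math. 33 (1979), 155--171.

\bibitem[L1]{L1} L. Lempert, \emph{The Dolbeault complex in infinite dimensions I}, J. Amer. Math. Soc. 11 (1998), 485--520.

\bibitem[L2]{L2} L. Lempert, \emph{The Dolbeault complex in infinite dimensions II}, J. Amer. Math. Soc. 12 (1999), 775--793; arXiv:math/9803117.

\bibitem[L3]{L3} L. Lempert, \emph{The Dolbeault complex in infinite dimensions III. Sheaf cohomology in Banach spaces}, Invent. Math. 142 (2000), 579--603.

\bibitem[LP]{LP} L. Lempert and I. Patyi, \emph{Analytic sheaves in Banach spaces}, Ann. Sci. \'Ecole Norm. Sup. (4) 40 (2007), 453--486.

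\bibitem[LT]{LT} J. Lindenstrauss and L. Tzafriri, \emph{Classical Banach spaces I}, Springer, Berlin, 1977.

\bibitem[M]{M} P. Mazet, \emph{Analytic sets in locally convex spaces}, North-Holland, Amsterdam, 1984.

\bibitem[P1]{P1} I. Patyi, \emph{On the $\db$-equation in a Banach space}, Bull. Soc. Math. France 128 (2000), 391--406; arXiv:math/9911045.

\bibitem[P2]{P2} I. Patyi, \emph{On holomorphic domination, I}, arXiv:0910.0476.

\bibitem[P3]{P3} I. Patyi, \emph{Plurisubharmonic domination in Banach spaces}, arXiv:1010.3740.

\bibitem[Pi]{Pi} G. Pisier, \emph{Holomorphic semi-groups and the geometry of Banach spaces}, Ann. of Math. 115 (1982), 375--392.

\bibitem[R]{R} P. Raboin, \emph{Le probl\`eme du $\db$ sur un espace de Hilbert}, Bull. Soc. Math. France 107 (1979), 225--240.

\bibitem[RW]{RW} J. Ryll and P. Wojtaszczyk, \emph{On homogeneous polynomials on a complex ball}, Trans. Amer. Math. Soc. 276 (1983), 107--116.

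\bibitem[S]{S} S. Simon, \emph{A Dolbeault isomorphism theorem in infinite dimensions}, arXiv:math/0509615.

\bibitem[YZ]{YZ} J. Yu and X. Zhang, \emph{$L^2$ estimates and existence theorems for the $\db$ operators in infinite dimensions, I}, J. Math. Pures Appl. 163 (2022), 518--548.

\end{thebibliography}
\end{document}
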